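# Heights of Fermat fibres over totally real fields

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $K$ be a totally real field, let $p$ and $r$ be odd primes, and consider the equation

$$x^p+y^p=z^r. \tag{1}$$

A *solution* is a triple of non-zero integers of $K$ satisfying (1), with $x$ and $y$ coprime. When $r=p$, any triple of non-zero elements of $K$ satisfying (1) is allowed. Darmon [Da1], [Da2] attached to a solution a fibre of a rigid local system of rank two. The modularity of this fibre was meant as a step towards the following consequence of the $abc$ conjecture.

CONJECTURE 1.1. *If $p$ is large in terms of $K$, then $x/y=\pm1$ in every solution of* (1).

Over $\mathbb Q$, the modularity that this program requires has now been proved [MPV]. The method still stops at newforms which it cannot eliminate; see [BCDF] and [CPV]. For $r=p$, the conjecture is known under hypotheses on the $S$-units of $K$ [FS].

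For a general $K$ and fixed exponents, the theorems of Faltings and of Darmon and Granville [DG] give finiteness, but no bound for the solutions. The known effective forms of Faltings' theorem need further input, such as a bound for a Mordell–Weil rank [GP], or a map to a Hilbert modular variety and a field of odd degree [Al].

We do not prove Conjecture 1.1. We prove that, over *every* totally real field and for almost all prime exponents, Fermat's equation can be solved by a finite computation. A similar statement holds for (1). Write $h$ for the absolute logarithmic Weil height, and put $\kappa=20003$. (No constant has been optimized.)

THEOREM 1.2. *Let $K$ be a totally real field. There are effectively computable constants $B$ and $p_0$, depending only on $K$, such that for $p\ge p_0$ every solution of* (1) *satisfies*
$$h(x/y)\le \exp\exp(p^{\kappa})$$
*in each of the following cases.*

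(a) *$r=p$, and $p$ divides the numerator of $\zeta_K(1-k)$ for at most $\sqrt p$ of the even integers $2\le k\le B\sqrt p$.*

(b) *$r\le p/B$, and the minus class group of $K(\zeta_p)$ has $r$-rank at most $p/200$.*

*The condition in* (a) *fails for only $O_K(\sqrt Z)$ primes $p\le Z$. For each $p$, the rank condition in* (b) *fails for only $O_K(\log p)$ primes $r$.*

For suitable composite exponents, the field need not be totally real.

THEOREM 1.3. *Let $K$ be any number field, of degree $d$, and let $m$ be an odd integer with $\varphi(m)/m\le 1/(24d)$. Let $n=mp$, where $p$ is a prime exceeding an effectively computable bound. Then every solution of $x^n+y^n=z^n$ in $K^\times$ satisfies $h(x/y)\le\exp\exp(n^\kappa)$.*

*Consequently, for every number field one can compute an exponent for which Fermat's Last Theorem holds over that field.*

The proofs do not use modularity. We replace the two-dimensional representation by the whole pro-$r$ fundamental group, and show that the Galois image at a Fermat fibre grows more slowly than the geometric monodromy. A Golod–Shafarevich argument then produces covers of unbounded degree, over one number field, on which the solution lifts and a trivial solution splits completely. The arithmetic Hodge index theorem on these covers bounds the height.

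Several ingredients have well-known sources. The Galois action on pro-$r$ fundamental groups was studied by Ihara [Ih], and a comparison of Galois and geometric growth underlies Kim's method [Ki]. Towers with a split rational point appear in [FKV], and the device of imposing deep relations on a tower in [HMR]. Our height inequality is a version of Runge's method on covers (cf. [Le]). It uses the index theorem in the manner of Mumford [Mu], with the Green functions of Bost [Bo]. The count of exceptional primes in (a) follows the idea of [C+].

Throughout, $C$ denotes an effectively computable constant which may change from line to line. It is absolute, except in Section 6, where it may depend on $K$.

## 2. The representation attached to a solution

Let $K$ be any number field, of degree $d$ and discriminant $D_K$. Fix an odd prime $r$ and an odd integer $n\ge\max(d,r)$, larger than a suitable absolute constant. Put $\zeta=e^{2\pi i/n}$ and $F=K(\zeta,\zeta_r)$.

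*Definition* 2.1. A *Fermat point* is an element $u\in K^\times$, with $u^n\neq1$, satisfying the following condition. For every finite place $v\nmid n$ of $K(\zeta)$ and every $a\not\equiv0 \pmod n$, the valuation $v(1-\zeta^{-a}u)$ is divisible by $r$ whenever it is positive.

Suppose that $x^n+y^n=z^r$ in non-zero integers of $K$ with $x,y$ coprime. Then $u=-x/y$ is a Fermat point. Indeed, if one factor $1-\zeta^{-a}u$ has positive valuation at $v\nmid n$, then the other factors are units, and so are $x$ and $y$. That valuation is therefore $v(1-u^n)=r\,v(z)$. Likewise, if $r\mid n$, any solution of $x^n+y^n=z^n$ in $K^\times$ gives a Fermat point, because $1-u^n$ is then an $r$-th power.

Fix a Fermat point $u$. Let $U=\mathbb A^1-\mu_n$, with coordinate $X$, and let $\Phi$ be the maximal pro-$r$ quotient of $\pi_1(U_{\overline K},0)$. It is free on the loops $y_a$, for $a\in\mathbb Z/n$, where $y_a$ reaches $\zeta^a$ along a ray and encircles it. Let $\Pi$ be the quotient of $\Phi$ by the relations

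$$y_0=1,\qquad y_0y_1\cdots y_{n-1}=1,\qquad y_a^r=1\quad(a\in\mathbb Z/n). \tag{2}$$

Thus $\Pi$ classifies the $r$-group covers which are unramified at $1$ and $\infty$ and whose ramification indices divide $r$.

The points $0$ and $u$ define sections $s_0$ and $s_u$ of the extension of $G_F$ by $\Phi$. Let $G_F$ act on $\Phi$ and $\Pi$ through $s_0$, and write $s_u(\sigma)=c(\sigma)s_0(\sigma)$. Put $Y_a=y_a-1$, let $V$ be the $\mathbb F_r$-span of the $Y_a$, and set

$$R=\mathbb F_r[[\Phi]]=\prod_{j\ge0}V^{\otimes j},\qquad A=\mathbb F_r[[\Pi]].$$

The *fibre at $u$* is the representation of $G_F$ on $R$, and on $A$, given by

$$T_\sigma(f)=c(\sigma)\,\sigma(f).$$

The rotation $X\mapsto\zeta X$ induces an automorphism $\rho:Y_a\mapsto Y_{a+1}$ of $R$. It fixes the base point and is defined over $F$, so $\rho$ commutes with every $\sigma\in G_F$. Since $\sigma$ preserves inertia groups up to conjugacy,

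$$\sigma(y_0)=f_\sigma^{-1}\,y_0^{\chi(\sigma)}f_\sigma,\qquad f_\sigma\in\Phi,\quad \chi(\sigma)\equiv1 \pmod r. \tag{3}$$

Let $\psi(\sigma)$ and $\gamma(\sigma)\in V$ be the linear terms of $f_\sigma$ and $c(\sigma)$. They can be read off from the Kummer covers $Z^r=1-\zeta^{-a}X$, which split at $X=0$. Writing $\langle\xi,\sigma\rangle\in\mathbb F_r$ for the Kummer pairing, one has

$$\psi(\sigma)\in\pm\sum_{a\ne0}\langle1-\zeta^{-a},\sigma\rangle Y_a+\mathbb F_rY_0,\qquad \gamma(\sigma)=\pm\sum_a\langle1-\zeta^{-a}u,\sigma\rangle Y_a. \tag{4}$$

The signs depend only on conventions.

Let $G$ be the Galois group of the maximal pro-$r$ extension of $F$ unramified outside $nr$, and let $S$ be the set of places of $F$ dividing $nr$.

LEMMA 2.2. *The representation $T$ on $A$ factors through $G$. The group $G$ is topologically generated by $g$ elements, where*
$$g\le \#S+[F:\mathbb Q]\left(\frac12+\frac{\log(2|D_K|nr)}{\log r}\right).$$

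*Proof.* By (3), the group $G_F$ acts trivially on the Frattini quotient of $\Phi$. Its image in $\Phi\rtimes\operatorname{Aut}\Phi$ is therefore a pro-$r$ group.

Let $\sigma$ lie in an inertia group at a place $v\nmid nr$. By Grothendieck's specialization theorem [SGA1, XIII], it acts trivially on $\Phi$. The element $c(\sigma)$ is described in [Be]. It is trivial if $u$ reduces to a point of $U$. If $u$ meets a puncture with multiplicity $e$ at $v$, it is conjugate to a power of the $e$-th power of the loop around that puncture. By Definition 2.1 and (2), it is trivial in $\Pi$ in every case.

By Kummer theory, $G$ needs at most $[F:\mathbb Q]/2+\#S+\log h_F/\log r$ generators, where $h_F$ is the class number. Minkowski's bound gives $h_F\le |D_F|\,\zeta_F(2)\le 2^{[F:\mathbb Q]}|D_F|$. Finally, the root discriminant of $F$ is at most $|D_K|nr$. □

Fix elements $\sigma_1,\dots,\sigma_g\in G_F$ which lift such a set of generators.

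## 3. Thin fibres

Choose a basis $v_1,\dots,v_n$ of $V$ and real weights $0<w_k<1$, and put $t=\max w_k$. For $f\in R$, let $\|f\|$ be the largest value of $w_{k_1}\cdots w_{k_j}$ over the monomials $v_{k_1}\cdots v_{k_j}$ which occur in $f$. This is a submultiplicative ultrametric norm. Operators on $R$ are given the operator norm.

*Definition* 3.1. These data form a *weight system* if

(a) $e^{-n}\le w_k\le n^{-1/2}$ for all $k$, and $1.015\le\sum_k w_k\le1.02$;

(b) for each $k$ there is a polynomial $P_k$ such that $v_k=P_k(\rho)Y_0$ and the operator $P_k(\rho)$ on $R$ has norm at most $w_k/t$.

*Examples.*

1. Any basis of $V$, with all $w_k=1.02/n$, is a weight system. Indeed, $\rho$ is then an isometry, and $V=\mathbb F_r[\rho]Y_0$.

2. Suppose that $n=r=p$. Fix $B\ge20$, put $\Lambda=B\sqrt p/10$, and set
$$v_k=\sum_{a\in\mathbb F_p}a^{p-k}Y_a\quad(0^0=1),\qquad w_k=\frac{1.02}{\Lambda}\,e^{-k/\Lambda}\qquad(1\le k\le p).$$
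Condition (a) holds when $p$ is large in terms of $B$. The operator $\rho-1$ lowers the degree of a polynomial in $a$ by exactly one. Hence $v_k\in(\rho-1)^{k-1}\mathbb F_p[\rho]Y_0$. It also follows that $\|\rho-1\|\le e^{-1/\Lambda}$ on $V$, and therefore on $R$. This gives (b).

Fix a weight system. For $f\in R$, let $L_f$ denote left multiplication by $f$. For $\psi\in V$, let $D_\psi$ be the continuous derivation of $R$ which commutes with $\rho$ and sends $Y_0$ to $[Y_0,\psi]$.

LEMMA 3.2. *One has $\|D_\psi\|\le\|\psi\|$, and for every $\sigma\in G_F$,*
$$T_\sigma=1+D_{\psi(\sigma)}+L_{\gamma(\sigma)}+\eta_\sigma,\qquad\|\eta_\sigma\|\le t^2 .$$
*In particular, $\|T_\sigma-1\|\le t$.*

*Proof.* We have $\|[Y_0,\psi]\|\le t\|\psi\|$. Since $r\ge3$, equation (3) shows that $\sigma(Y_0)-Y_0-[Y_0,\psi(\sigma)]$ has no term of degree less than $3$, so its norm is at most $t^3$. Applying $P_k(\rho)$ gives
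$$\|D_\psi v_k\|\le\|\psi\|\,w_k,\qquad \|\sigma(v_k)-v_k-D_{\psi(\sigma)}v_k\|\le t^2w_k.$$
Expanding products, we get $\|D_\psi\|\le\|\psi\|$ and $\|\sigma-1-D_{\psi(\sigma)}\|\le t^2$. It remains to multiply by $c(\sigma)$, which satisfies $\|c(\sigma)-1-\gamma(\sigma)\|\le t^2$. □

The *mass* of a family of vectors or of operators is the sum of their norms.

*Definition* 3.3. The Fermat point $u$ is *thin* if, for some weight system, the algebra of operators on $R$ generated by $T_{\sigma_1},\dots,T_{\sigma_g}$ is contained in the span of a family $\Omega$ of mass at most $200$.

By contrast, the monomials which span $R$ itself have infinite mass, because $\sum w_k>1$.

Let $\iota$ be the automorphism $Y_a\mapsto Y_{-a}$ of $R$, and let $V=V^+\oplus V^-$ be the decomposition into eigenspaces. The next criterion is the one that applies to real points.

PROPOSITION 3.4. *Suppose that there is a weight system with the following properties.*

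(a) *Its basis is the union of a basis of $V^+$ and a basis of $V^-$, each of mass at most $0.511$.*

(b) *All the $\psi(\sigma)$ and $\gamma(\sigma)$ lie in $V^+\oplus W$, where $W$ is spanned by a set of basis vectors of $V^-$ of mass at most $0.01$.*

(c) *$g\,t^2\le0.01$.*

*Then $u$ is thin.*

*Proof.* Put $\alpha=0.511$. The *main letters* are the operators $D_v$ and $L_v$, where $v$ runs over the basis of $V^+$. The *minor letters* are the $D_v$ and $L_v$ for $v$ in the basis of $W$, together with $\eta_{\sigma_1},\dots,\eta_{\sigma_g}$. These two families have mass at most $2\alpha$ and $0.03$ respectively. By Lemma 3.2, each $T_{\sigma_i}-1$ is a linear combination of letters.

The total mass of the letters may exceed $1$, so we must use relations among them. Let $v,v'\in V^+$. Then
$$D_vL_{v'}=L_{v'}D_v+L_{D_v(v')}.$$
Since $\iota\rho\iota=\rho^{-1}$ and $\iota v=v$, the derivation $D_v$ commutes with $\iota$. It also maps $V$ into $[V,V]$. Hence
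$$D_v(v')\in[V,V]^{\iota}=[V^+,V^+]\oplus[V^-,V^-].$$
It follows that any product of two main letters lies in the span of the following operators:

- $D_vD_{v'}$, $L_vD_{v'}$ and $L_vL_{v'}$, for $v,v'$ in the basis of $V^+$;
- $L_{[v_i,v_j]}$, for $v_i,v_j$ in the basis of $V^-$ with $i<j$.

Adjoin to these all products of two letters of which at least one is minor. The resulting family $\Omega_2$ spans every product of two letters, and its mass is at most
$$\tfrac72\alpha^2+4\alpha(0.03)+(0.03)^2<0.98.$$
Let $\Omega$ consist of all words in $\Omega_2$, preceded by at most one letter. Its span contains every word in the letters. Its mass is at most $(1+2\alpha+0.03)/0.02<200$. □

## 4. Split covers

Say that a finite cover of $\mathbb P^1$ has *length at most $\ell$* if its geometric monodromy group has a normal series with at most $\ell$ steps whose quotients are elementary abelian $r$-groups.

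PROPOSITION 4.1. *Assume that $u$ is thin. There is an extension $E/F$ of degree at most $\exp(n^{20001})$ with the following property. For every $I\ge3$, there are a smooth projective geometrically connected curve $Y$ over $E$ and a map $Y\to\mathbb P^1_E$ of degree at least $I$ such that*

(a) *the map is unramified outside $\mu_n$, and has length at most $C(\log n+\log\log I)$;*

(b) *every point above $0$ is $E$-rational;*

(c) *some point above $u$ is $E$-rational.*

*Proof.* Give $A$ the quotient norm. For $\sigma\in G$, let $|\sigma|\le t$ be the norm of $T_\sigma-1$ acting on $A$. Since $c(\sigma)=T_\sigma(1)$, the element $c(\sigma)-1$ of $A$ and the operator $\sigma-1$ on $A$ both have norm at most $|\sigma|$. Conversely, $|\sigma|$ is small as soon as $c(\sigma)-1$ and the $\sigma(v_k)-v_k$ are small in $A$. So the sets $G(\delta)=\{\sigma:|\sigma|<\delta\}$ are open normal subgroups of $G$.

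*The field $E$.* Let $\nu(\delta)$ be the dimension of the span of the $T_\sigma$ acting on $A$, modulo operators of norm less than $\delta$. The $\sigma_i$ generate the finite group $G/G(\delta)$, and passing from $R$ to $A$ does not increase norms. Thinness therefore gives

$$\nu(\delta)\le\#\{b\in\Omega:\|b\|\ge\delta\}\le200/\delta. \tag{5}$$

For each value $\tau>0$ taken by $|\sigma|$, the map $\sigma\mapsto T_\sigma-1$ embeds $\{|\sigma|\le\tau\}/G(\tau)$ in the additive group of operators modulo those of norm less than $\tau$. Lift a basis of each of these $\mathbb F_r$-spaces to $G$, and let $\mathcal G$ be the set of all the lifts. At most $\nu(\delta)$ of them satisfy $|\sigma|\ge\delta$. Hence, by (5),
$$\sum_{\sigma\in\mathcal G}|\sigma|\le200,\qquad [G:G(\delta)]\le r^{200/\delta}.$$

Put $\delta_0=n^{-20000}$, and let $E$ be the fixed field of $G(\delta_0)$. Its degree satisfies the stated bound. The set $\mathcal G_0=\mathcal G\cap G(\delta_0)$ generates $G(\delta_0)$ topologically, modulo the kernel of $T$. With $\theta=1+1/(1000\log n)$, we have
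$$\sum_{\sigma\in\mathcal G_0}|\sigma|^\theta\le200\,\delta_0^{\theta-1}=200e^{-20}<10^{-6}.$$

*A large quotient with trivial Galois action.* Let $\bar A$ be the quotient of $A$ by the closed two-sided ideal generated by the $\sigma(v_k)-v_k$, for $\sigma\in\mathcal G_0$ and $1\le k\le n$. The action of $G_E$ through $s_0$ is trivial on $\bar A$.

As a quotient of $R$, the algebra $\bar A$ is defined by a family $\mathcal R$ of relations without constant term. This family consists of the relations from (2), and of lifts of the $\sigma(v_k)-v_k$ having norm at most $|\sigma|w_k$. Since $y_a^r-1=Y_a^r$, and since $n$ is large,

$$\sum_{f\in\mathcal R}\|f\|^\theta\le2t+nt^3+1.02\cdot10^{-6}\le0.002. \tag{6}$$

The weights smaller than $n^{-2}$ have sum at most $1/n$, so

$$\sum_kw_k^\theta\ge e^{-0.002}(1.015-1/n)\ge1.01. \tag{7}$$

Let $\bar A_\tau$ be the quotient of $\bar A$ by the elements of quotient norm less than $\tau$, and put $a(\tau)=\dim\bar A_\tau$. Thus $a(\tau)=0$ for $\tau>1$. For $\tau\le1$ we have Vinberg's form of the Golod–Shafarevich inequality (cf. [Er, §2]):

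$$a(\tau)\ge\sum_ka(\tau/w_k)-\sum_{f\in\mathcal R}a(\tau/\|f\|). \tag{8}$$

To see this, consider the map $\bigoplus_k\bar A_{\tau/w_k}\to\bar A_\tau$ which sends $(b_k)$ to $\sum b_kv_k$. Its kernel is the sum, over the relations $f=\sum f_kv_k$, of the images of the maps $b\mapsto(bf_k)_k$ defined on $\bar A_{\tau/\|f\|}$.

Put $J(\delta)=\int_\delta^\infty a(\tau)\tau^{\theta-1}d\tau$, a non-increasing function of $\delta$. Integrate (8), and use (6), (7) and $w_k\ge e^{-n}$. This gives
$$J(\delta)\ge1.01\,J(e^n\delta)-0.002\,J(\delta),$$
and so $J(\delta)\ge1.007\,J(e^n\delta)$. Since $J(1/2)\ge1/4$, we obtain $J(e^{-nj}/2)\ge1.007^j/4$ for every integer $j\ge0$. Hence there is a $\tau\in[e^{-nj}/2,1]$ with
$$\tau\,a(\tau)\ge\frac{1.007^j}{4(nj+1)}.$$
Choose $j\le C\log(nI)$ so that the right-hand side is at least $200I$, and fix such a $\tau$.

*The cover.* Let $\Gamma$ be the image of $\Pi$ in $\bar A_\tau^\times$. It is a finite $r$-group on which $G_E$ acts trivially. So $\Phi\to\Gamma$ extends to a homomorphism $\pi_1(U_E,0)\to\Gamma$ which is trivial on $s_0(G_E)$. Let $H$ be the image of $s_u(G_E)$.

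The group $H$ consists of the images of the elements $c(\sigma)=T_\sigma(1)$. By (5), it spans a subspace of $\bar A_\tau$ of dimension at most $200/\tau$. The cosets of $H$ in $\Gamma$ together span $\bar A_\tau$, and so
$$[\Gamma:H]\ge\tau a(\tau)/200\ge I.$$
Let $Y$ be the cover attached to the set $\Gamma/H$. It is geometrically connected, it satisfies (b) and (c), and by (2) it is unramified at $\infty$.

Finally, the augmentation ideal $\mathfrak m$ of $\bar A_\tau$ satisfies $\mathfrak m^{nj+1}=0$, because $t\le1/e$. The normal subgroups $\Gamma\cap(1+\mathfrak m^{2^i})$ have elementary abelian successive quotients. So the length of $Y$ is at most $1+\log_2(nj+1)$, which gives (a). □

## 5. Heights

PROPOSITION 5.1. *Let $E\supset F$ be a number field of degree $N$, and let $s$ be an integer with*
$$s\ge N+\#\{\text{finite places } v \text{ of } E:\ |u|_v<1\}.$$
*Let $Y\to\mathbb P^1_E$ be a geometrically connected cover of degree at least $2s$, unramified outside $\mu_n$ and of length at most $\ell$. Assume that all the points $Q_i$ above $0$, and some point $P$ above $u$, are $E$-rational. Then*
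$$h(u)\le10\,n\,s\,\lambda,\qquad\text{where }\ \lambda=\log2+2\ell\log r.$$

*Proof.* Let $|\cdot|_v$ extend a standard absolute value of $\mathbb Q$, and let $N_v$ be the local degree. Put $\varepsilon_v=|r|_v^{2\ell}$ if $v$ is finite and $\varepsilon_v=1/2$ otherwise, and put
$$\varepsilon'_v=\varepsilon_v\min\bigl(1,\min_a|u-\zeta^a|_v\bigr).$$
Then

$$\sum_vN_v\log\varepsilon_v=-N\lambda,\qquad\sum_vN_v\log\varepsilon'_v\ge-N\lambda-Nn\bigl(h(u)+\log2\bigr). \tag{9}$$

*Splitting over discs.* We claim that, at every place $v$, the cover is geometrically trivial over the open discs $|X|_v<\varepsilon_v$ and $|X-u|_v<\varepsilon'_v$. At an archimedean place this holds even for the discs of twice the radius, which contain no branch point.

Let $v$ be finite, and work over the completion of $\overline{E}_v$. An étale cyclic cover of degree $r$ of the closed disc $|w|\le1$ is obtained by extracting the $r$-th root of a unit $1+\sum_{i\ge1}b_iw^i$, with $|b_i|<1$. The binomial series for this root converges on $|w|\le|r|_v^2$. So each step of the normal series multiplies the radius of splitting by at worst $|r|_v^2$. The claim follows by exhausting the open discs by closed ones.

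*The model.* Start from $\mathbb P^1_{\mathcal O_E}$. Blow up closed points on the closure of $0$, and then on the closure of $u$, until the residue discs of these two sections are the discs just described. The two requirements are compatible, because $\varepsilon'_v=\varepsilon_v$ whenever $|u|_v<1$. Call the resulting regular model $\mathcal X$, and let $\mathcal Y$ be its normalization in $Y$.

The map $\mathcal Y\to\mathcal X$ is étale along the closures of $P$ and of the $Q_i$. Indeed, the completed local ring of $\mathcal X$ at a closed point of either section is $\mathcal O_v[[w]]$, where $w$ is a coordinate on the corresponding disc. The analytic branch of $Y$ through $P$ or $Q_i$ is defined over $E_v$. On this branch, a function integral over $\mathcal O_v[[w]]$ is bounded by $1$, and so lies in $\mathcal O_v[[w]]$. The corresponding completed local ring of $\mathcal Y$ is therefore $\mathcal O_v[[w]]$ itself. Resolve the singularities of $\mathcal Y$; this changes nothing near these sections.

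*Intersection numbers.* At each archimedean place, give $Q_i$ the Green function which equals $\log(\varepsilon_v/|X|_v)$ on the disc through $Q_i$ and is zero elsewhere. Give $P$ the Green function defined in the same way by $\log(\varepsilon'_v/|X-u|_v)$. We obtain arithmetic divisors $\hat Q_i$ and $\hat P$ on $\mathcal Y$, with Green functions of class $L^2_1$ in the sense of [Bo].

The Hodge index theorem of Faltings and Hriljac holds for such divisors [Bo, §5]: if $\hat D$ has degree zero on the generic fibre, then $\hat D^2\le0$.

By étaleness, the $\hat Q_i$ have disjoint supports at every place, and the self-intersections can be computed on $\mathcal X$. Thus
$$\hat Q_i\cdot\hat Q_j=0\quad(i\ne j),\qquad \hat Q_i^2=\sum_vN_v\log\varepsilon_v,\qquad\hat P^2=\sum_vN_v\log\varepsilon'_v.$$

All local contributions to $\hat P\cdot\hat Q_i$ are non-negative. At an archimedean place, the contribution is the value at $P$ of the Green function of $Q_i$, plus the mean of the Green function of $P$ over the boundary of the disc through $Q_i$.

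A given place contributes for at most one index $i$. At a finite place this is because the closures of the $Q_i$ are disjoint. At an archimedean place it is because the intersection of two discs is connected. Moreover, a finite place contributes only if $|u|_v<1$. Hence $\hat P\cdot\hat Q_i$ is non-zero for at most $s$ indices.

If $|u|_v<\varepsilon_v$, then $P$ lies on the disc through one of the $Q_i$, and $v$ contributes at least $N_v\log(\varepsilon_v/|u|_v)$. Therefore
$$\sum_i\hat P\cdot\hat Q_i\ge\sum_vN_v\log^+(\varepsilon_v/|u|_v)\ge N\bigl(h(u)-\lambda\bigr).$$

*The inequality.* Choose disjoint sets $\Sigma$ and $\Sigma'$ of $s$ indices each, with $\Sigma$ containing every $i$ for which $\hat P\cdot\hat Q_i\neq0$. The divisor
$$\hat D=\hat P+n\sum_{i\in\Sigma}\hat Q_i-\Bigl(n+\frac1s\Bigr)\sum_{i\in\Sigma'}\hat Q_i$$
has degree zero. By (9) and the index theorem,
$$0\ge\frac{\hat D^2}{N}\ge-\lambda-n\bigl(h(u)+\log2\bigr)+2n\bigl(h(u)-\lambda\bigr)-5n^2s\lambda.$$
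The proposition follows. □

THEOREM 5.2. *A thin Fermat point satisfies $h(u)\le\exp\exp(n^\kappa)$.*

*Proof.* Let $E$ be the field of Proposition 4.1. Its degree $N$ over $\mathbb Q$ is at most $\exp(n^{20002})$. Write $h=h(u)$. We may assume that $\log h\ge\max(n,N)$.

The product of the rational primes lying below a place with $|u|_v<1$ is at most $e^{dh}$. There are therefore at most $Cnh/\log h$ such primes, and we may take
$$s\le CnN\,\frac{h}{\log h}.$$

Apply Proposition 4.1 with $I=2s$. This is legitimate because $E$ does not depend on $I$. The resulting cover has length at most $C\log\log h$, so that $\lambda\le C(\log\log h)^2$. Proposition 5.1 now gives
$$h\le Cn^2N\,\frac{h\,(\log\log h)^2}{\log h}.$$
Hence $\log h\le(Cn^2N)^2\le\exp(n^{20003})$. □

## 6. Proof of the main results

*Proof of Theorem* 1.2. Take $n=p$ and $u=-x/y$. We choose $B$ large in terms of $K$, and then $p_0$ large in terms of $B$ and $K$. In particular, $p$ is unramified in $K$. By Theorem 5.2, it is enough to verify the hypotheses of Proposition 3.4. Since $\#S\le2[F:\mathbb Q]$, Lemma 2.2 gives

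$$g\le C\,[F:\mathbb Q]\,\frac{\log p}{\log r}. \tag{10}$$

The field $K'=K(\zeta)$ is a CM field. For $a\not\equiv 0\pmod p$, put
$$\xi_a=\frac{1-\zeta^{-a}u}{1-\zeta^{a}u}.$$
By (4), the components of $\gamma(\sigma)$ and $\psi(\sigma)$ in $V^-$ are, respectively,

$$\pm\frac12\sum_{a\ne0}\langle\xi_a,\sigma\rangle Y_a\qquad\text{and}\qquad\pm\frac12\langle\zeta,\sigma\rangle\sum_{a=1}^{p-1}aY_a. \tag{11}$$

Since $u$ is totally real, complex conjugation inverts $\xi_a$. Every valuation of $\xi_a$ is divisible by $r$, for the following reasons.

- At a place $v\nmid p$ where $u$ is integral, this is Definition 2.1.
- Where $u$ is not integral, the numerator and the denominator have the same valuation.
- The places above $p$ are totally ramified over $K$. They are fixed by complex conjugation, so $\xi_a$ is a unit there.

Let $\mathrm{Sel}^-$ be the minus part of the group of classes in $K'^\times/K'^{\times r}$ all of whose valuations are divisible by $r$. It contains the $\xi_a$, and there is an exact sequence

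$$0\longrightarrow\mu(K')/r\longrightarrow\mathrm{Sel}^-\longrightarrow\mathrm{Cl}(K')[r]^-\longrightarrow0. \tag{12}$$

*Case* (b). Here $\zeta$ is an $r$-th power, so the second vector in (11) is zero. By (12), the first lies in a subspace $W\subset V^-$ which is independent of $\sigma$ and has dimension at most $1+p/200$. Use Example 1, with a basis adapted to $V^+$, $V^-$ and $W$. Conditions (a) and (b) of Proposition 3.4 then hold. Since $3\le r\le p/B$ and $p\ge B^2$, inequality (10) gives
$$g\le C\,p\,r\,\frac{\log p}{\log r}\le \frac{Cp^2}{B}.$$
As $t=1.02/p$, condition (c) holds when $B$ is large.

*Case* (a). Use Example 2. The vector $v_k$ lies in $V^+$ for odd $k$ and in $V^-$ for even $k$. Each of these two families has mass at most
$$\frac{1.02}{2\Lambda\sinh(1/\Lambda)}\le0.51,$$
which is condition (a). By (10) we have $g\le Cp$. So $gt^2\le C/B^2$, and condition (c) holds when $B$ is large.

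It remains to check (b). The second vector in (11) is a multiple of $v_{p-1}$. For even $k$, the coefficient of $v_k$ in the first is
$$\pm\frac12\Bigl\langle\prod_{a=1}^{p-1}\xi_a^{\,a^{k-1}},\sigma\Bigr\rangle.$$
The product lies in the $\omega^{1-k}$-eigenspace of $\mathrm{Sel}^-$, where $\omega$ is the mod $p$ cyclotomic character of $\mathrm{Gal}(K'/K)$.

We now use Herbrand's theorem for totally real fields, which follows from the main conjecture [Wi]. It states that if $k$ is even, $2\le k\le p-3$, and $p$ does not divide the numerator of $\zeta_K(1-k)$, then the $\omega^{1-k}$-eigenspace of $\mathrm{Cl}(K')\otimes\mathbb Z_p$ is trivial. For such $k$ we have $\omega^{1-k}\neq\omega$, so the coefficient of $v_k$ vanishes by (12).

We may therefore take $W$ to be spanned by at most $\sqrt p$ vectors $v_k$ with $k\le B\sqrt p=10\Lambda$, together with the $v_k$ for even $k>10\Lambda$. Their mass is at most
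$$\frac{10.2}{B}+10^{-4},$$
which is less than $0.01$ once $B\ge2000$. This proves the height bound in both cases.

*The exceptional primes.* By the functional equation and the standard bound for its denominator, $\zeta_K(1-k)$ has a non-zero numerator of size at most $k^{Ck}$ for even $k$. This numerator has at most $Ck\log k/\log Z$ prime factors in $(Z,2Z]$. Summing over $k\le B\sqrt{2Z}$ gives $O_K(Z)$ pairs $(p,k)$. Each prime in $(Z,2Z]$ for which (a) fails accounts for more than $\sqrt Z$ of these pairs. So there are $O_K(\sqrt Z)$ such primes, and we sum over dyadic intervals.

If the rank condition in (b) fails for $r$, then the $r$-part of the class number of $K'$ exceeds $r^{p/200}$. The logarithm of this class number is at most $Cp\log p$. So there are $O_K(\log p)$ such primes $r$. □

*Proof of Theorem* 1.3. Take $r=p$ and $u=-x/y$, with $p\ge2m|D_K|$ and with $n=mp$ as large as Section 2 requires. Then $F=K(\zeta_n)$ has degree at most $d\varphi(m)p\le n/24$.

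A place of $F$ dividing $m$ has norm greater than $p$, since its residue field contains the $p$-th roots of unity. Hence $\#S\le2[F:\mathbb Q]$, and Lemma 2.2 gives $g\le6[F:\mathbb Q]\le n/4$. In the weight system of Example 1, the operators $T_{\sigma_i}-1$ have mass at most $gt<1/2$. The words in these operators have mass at most $2$. So $u$ is thin, and Theorem 5.2 applies.

For the last assertion, let $h_0>0$ be an effective lower bound for the non-zero heights of elements of $K$. Choose a multiple $M$ of the number of roots of unity in $K$ such that $Mh_0>\exp\exp(n^\kappa)$. Suppose that $x^{nM}+y^{nM}=z^{nM}$ in $K^\times$. Then
$$M\,h(x/y)\le\exp\exp(n^\kappa),$$
so $x/y$ is a root of unity and $x^{nM}=y^{nM}$. This makes $2$ an $nM$-th power in $K$, which is impossible because $nM>d$. □

*Remarks.*

1. A solution of Fermat's equation of exponent $n$ gives one of exponent $p$ for every prime $p\mid n$. The primes excluded from Theorem 1.2(a) satisfy $\sum p^{-s}<\infty$ for every $s>1/2$. So, over a totally real field, the Fermat curve of degree $n$ has effectively bounded rational points for all but $O_{K,\epsilon}(Z^{1/2+\epsilon})$ degrees $n\le Z$.

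2. Definition 2.1 places no condition on $1-u$. When $n=p$, it involves only primes of $K$ whose norm is congruent to $1$ modulo $p$. Theorem 1.2 therefore holds, with the same bound, for every equation $x^p+y^p=bz^r$ in which $b$ is a non-zero integer of $K$ having no prime factor of that kind.
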